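# Existentially closed II₁ factors have continuum many theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are continuum many pairwise non-elementarily equivalent existentially closed II₁ factors, both among all factors and among Connes-embeddable ones. The theory of the infinitely generic factors is equivalent to second-order arithmetic, and that of the hyperfinite factor $R$ to first-order arithmetic. Moreover, $R$ is the only separable existentially closed model of its theory, and the analogous statement holds at every level of the quantifier hierarchy.

## 1. Introduction

Throughout, $\mathcal K$ is either the class of all tracial von Neumann algebras or the class of *embeddable* ones, those that embed in an ultrapower of $R$. The existentially closed (e.c.) members of $\mathcal K$ are II₁ factors, and $R$ is an e.c. embeddable factor [FGHS].

**Are all e.c. members of $\mathcal K$ elementarily equivalent?** In the embeddable case, Goldbring and Hart call this "a major open question" [GH1].

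### Previous results

- All e.c. embeddable factors have the ∀∃-theory of $R$ [FGHS]. That paper asks whether $\mathrm{Th}(R)$ is ∀∃-axiomatizable. It also claims that $R$ is infinitely generic, but the proof is incorrect, and the claim became [G1, Question 3.4].
- Whether finitely and infinitely generic factors have the same theory was open [GJKP, §2.1].
- $\mathrm{Th}(R)$ is hyperarithmetical. *If* some e.c. II₁ factor has a non-hyperarithmetical theory, then there are continuum many theories of e.c. factors [GH2].
- The universal theories of $R$ and of locally universal factors are not computable [GH3, AM]. Whether $R$ interprets arithmetic is the first part of [G2, Question 7.1].
- $\mathrm{Th}(R)$ is not model complete [FGHS]; see [FJP] for a generalization. This rules out quantifier reduction to one block.
- Continuum many theories are known among McDuff factors [BCI], full factors [P] and matrix ultraproducts [AG, AT2]. These results do not distinguish e.c. factors.

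### New results

**Theorem A.** For both choices of $\mathcal K$:

1. The theory of the infinitely generic factors is many-one equivalent to true second-order arithmetic.
2. There are $2^{\aleph_0}$ pairwise non-elementarily equivalent separable e.c. factors.
3. Finitely generic and infinitely generic factors are not elementarily equivalent.

**Theorem B.** $R$ interprets $(\mathbb N,+,\cdot)$ without parameters, and $\mathrm{Th}(R)$ is many-one equivalent to true first-order arithmetic. In particular, $R$ is not infinitely generic. Its theory has neither an axiomatization nor a quantifier reduction with boundedly many quantifier blocks. Also, no II₁ factor has a computable theory.

Write $M\preccurlyeq_nN$ if the inclusion $M\subseteq N$ preserves the values of formulas with at most $n$ quantifier blocks. A member $M$ of a class $\mathcal C$ is *$n$-closed in $\mathcal C$* if $M\preccurlyeq_nN\in\mathcal C$ implies $M\preccurlyeq_{n+1}N$. Thus $0$-closed means e.c.

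**Theorem C.** Let $n\geq0$. Every separable $n$-closed model of $\mathrm{Th}(R)$ is isomorphic to $R$. In particular, no separable e.c. embeddable factor other than $R$ is elementarily equivalent to $R$. Every other separable model of $\mathrm{Th}(R)$ begins a $\preccurlyeq_n$-chain of models whose completed union is not a model.

### Method

Spada [S] develops real-valued infinite forcing along the relations $\preccurlyeq_n$. His key step obtains a uniform gap by compactness and amplifies it by a Łukasiewicz power. In a generic model, a formula is then approximated from below by formulas of lower complexity. We use a metric form of this "approximate Lablanquie lemma" for Theorems A(2) and C. The same amplification extracts two-valued arithmetic from real-valued formulas.

The new operator-algebraic ingredient is Proposition 5: in a suitable generic factor, one formula defines every countable set, up to a prescribed error.

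The strategy for Theorem A follows the discrete theory of Hirschfeld and Wheeler [HW], as anticipated in [GH2]. Subalgebras are defined by spectral gap in [G3, FJP, AT2], and the controlled shift in Lemma 3(a) also appears in [AT2]. Lemma 4 is modelled on the wreath product embedding of B. H. and H. Neumann.

## 2. Preliminaries

Embeddings are unital and trace-preserving. Separability refers to $\|\cdot\|_2$. Variables range over the operator-norm unit ball $M_1$, and $d$ is the $\|\cdot\|_2$-distance, with the maximum metric on tuples. The letters $p,q$ denote tuples of parameters. Put $[t]=\max(0,\min(1,t))$.

*Formulas* are built from $\operatorname{Re}\tau(f)$ and $\|f\|_2$, where $f$ is a $*$-polynomial over $\mathbb Q(i)$, using rational affine combinations, $\min$, $\max$, $\sup$ and $\inf$. They are bounded and Lipschitz, have computable prenex forms, and are uniformly dense among all continuous formulas. We identify $\mathrm{Th}(M)$ with the set of pairs $(\varphi,r)$, where $\varphi$ is a sentence, $r\in\mathbb Q$ and $\varphi^M>r$.

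As in [S], $\sup$ plays the role of ∃. A $\Sigma_n$ formula has $n$ alternating, possibly empty, blocks beginning with $\sup$, and $\Pi_n$ is the dual class. Along a $\preccurlyeq_n$-extension, $\Sigma_{n+1}$ values can only increase and $\Pi_{n+1}$ values can only decrease.

The class $\mathcal K$ is universally axiomatizable. It is closed under tensor products and under crossed products by cyclic groups (see [FGHS, §3]). It is also closed under free products of separable algebras amalgamated over a hyperfinite subalgebra [BDJ, Corollary 4.5].

We use the following facts from [FGHS, §§1, 4, 5], none of which depends on the incorrect claim above.

- Elementary subalgebras of e.c. algebras are e.c.
- Two extensions in $\mathcal K$ of an e.c. algebra can be amalgamated in $\mathcal K$.
- Every member of $\mathcal K$ embeds in an infinitely generic one.
- Infinitely generic algebras are e.c. and share one theory, and embeddings between them are elementary.

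**Lemma 1** (approximate Lablanquie lemma, after [S, §4]). Let $\mathcal C$ be an axiomatizable class. Then $M\in\mathcal C$ is $n$-closed if and only if, for every $\varphi\in\Pi_{n+1}$ and every tuple $\bar a$ in $M_1$,
$$\varphi^M(\bar a)=\sup\{\psi^M(\bar a):\psi\in\Sigma_{n+1},\ \psi\leq\varphi\text{ throughout }\mathcal C\}.$$
It suffices to check a dense set of tuples $\bar a$.

*Proof.* If the equality holds and $M\preccurlyeq_nN\in\mathcal C$, then $\varphi^N(\bar a)\geq\psi^N(\bar a)\geq\psi^M(\bar a)$ for each such $\psi$. Hence $\varphi^N(\bar a)=\varphi^M(\bar a)$.

Conversely, let $M$ be $n$-closed and let $r<\varphi^M(\bar a)$ be rational. Consider all conditions $\chi(\bar a,\bar b)\geq0$ true in $M$, with $\chi\in\Sigma_n\cup\Pi_n$. Together with $\varphi(\bar a)\leq r$, they are unsatisfiable in $\mathcal C$. By compactness there are finitely many of them, $\chi_1,\dots,\chi_l$, and a gap $\eta>0$ such that, throughout $\mathcal C$,
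$$\chi(\bar x,\bar y):=\min(0,\chi_1,\dots,\chi_l)\geq-\eta\quad\Longrightarrow\quad\varphi(\bar x)>r.$$
Choose an integer $m>0$ such that $r-m\eta$ is a lower bound for $\varphi$. Then $\psi(\bar x)=\sup_{\bar y}(r+m\chi(\bar x,\bar y))$ is $\Sigma_{n+1}$, satisfies $\psi\leq\varphi$, and has $\psi^M(\bar a)=r$. ∎

**Lemma 2.** There is an e.c. algebra $\mathbf M\in\mathcal K$, with the theory of the infinitely generic factors, such that:

1. If $Q\preccurlyeq\mathbf M$ is a separable elementary subalgebra, every separable extension of $Q$ in $\mathcal K$ embeds in $\mathbf M$ over $Q$.
2. Any two Haar unitaries in $\mathbf M$ are unitarily conjugate.

*Proof.* Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. Build an increasing chain $(M_\xi)_{\xi<\omega_1}$ of infinitely generic algebras with $M_\xi\subseteq M_\xi^{\mathcal U}\subseteq M_{\xi+1}$. The chain is elementary, and its union $\mathbf M$ is complete and e.c.

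Each $Q$ as in (1) is e.c. and lies in some $M_\xi$. Its separable extensions in $\mathcal K$ therefore embed over $Q$ in $Q^{\mathcal U}\subseteq M_{\xi+1}$. Two Haar unitaries in the factor $M_\xi$ are approximately conjugate, hence conjugate in $M_\xi^{\mathcal U}$. ∎

## 3. One formula defines all countable sets

A unitary $s$ is *$m$-uniform* if $s^m=1$ and $\tau(s^j)=0$ for $0<j<m$. It is *$\infty$-uniform* if it is Haar, and we put $\mathbb Z_\infty=\mathbb Z$. Call $m$ *admissible* if $m=\ell^2+\ell$ for a prime $\ell$.

**Lemma 3.** There is a formula $\alpha(x;p)$ with the following property. Suppose that either

- (a) $M$ is a II₁ factor and $s\in M$ is $m$-uniform with $m$ admissible, or
- (b) $M=\mathbf M$ and $s\in M$ is Haar.

Put $A=W^*(s)$. Then, for some $p$, the function $\alpha(\cdot\,;p)$ vanishes on $A_1$, and $\alpha(x;p)\geq d(x,A_1)$ for all $x\in M_1$.

*Proof.* Let $\Gamma=\mathrm{SL}_3(\mathbb Z)$, with a finite generating set $S$. By property (T) there is an integer $\kappa$ such that every homomorphism $\pi:\Gamma\to U(M)$ satisfies
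$$\|y-E_{\pi(\Gamma)'\cap M}(y)\|_2\leq\kappa\sum_{g\in S}\|[\pi(g),y]\|_2 .$$
Regard the $\pi(g)$, $g\in S$, as parameters, and put
$$\nu(x)=\sup_y\Big(\|[x,y]\|_2-2\kappa\sum_{g\in S}\|[\pi(g),y]\|_2\Big),\qquad N=(\pi(\Gamma)'\cap M)'\cap M.$$
By the first inequality, $\nu(x)$ is the supremum of $\|[x,y]\|_2$ over contractions $y\in\pi(\Gamma)'\cap M$. So $\nu$ vanishes on $N_1$. Also $\nu(x)\geq\|x-E_N(x)\|_2$, because $E_N(x)$ lies in the closed convex hull of the conjugates of $x$ under $U(\pi(\Gamma)'\cap M)$.

It suffices to find $\pi$ and a unitary $u\in A'\cap M$ such that
$$A\subseteq N,\qquad E_N(uxu^*)=E_A(x)\quad(x\in N).\tag{1}$$
Indeed, $\alpha(x)=3\nu(x)+\|[x,u]\|_2$ then vanishes on $A_1$. For $x'=E_N(x)$, condition (1) gives
$$\|x'-E_A(x')\|_2\leq\|[x',u]\|_2\leq\|[x,u]\|_2+2\nu(x),$$
so $d(x,A_1)\leq\alpha(x)$.

(a) Choose a unital copy of $M_m(\mathbb C)\otimes M_m(\mathbb C)$ in $M$ in which $A$ is the diagonal of the first factor. The group $\Gamma$ acts 2-transitively on the projective plane over $\mathbb F_\ell$, so it has an irreducible representation $\pi$ of dimension $m$. Place $\pi$ in the first factor. Then $N=M_m(\mathbb C)\otimes1$, and (1) holds for $u=\sum_je_{jj}\otimes V^j$, where $V$ is the cyclic shift.

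(b) Since $\Gamma$ is residually finite, $L(\Gamma)$ embeds in $R^{\mathcal U}$ and hence in $\mathbf M$. Let $\pi$ be the resulting representation. By Lemma 2(2), we may assume $s=\pi(g)$ for some $g$ of infinite order. Thus $A\subseteq N$.

We claim that $N$ is separable. Let $Q\preccurlyeq\mathbf M$ be separable and contain $\pi(\Gamma)$, and suppose $x\in N_1\setminus Q$. The type of $x$ over $Q$ is approximately finitely satisfiable in $Q$. So it has a realization, in an elementary extension, at distance at least $d(x,Q)>0$ from $x$. Hence some elementary extension $M^*$ of $\mathbf M$ has an automorphism $\theta$ that fixes $Q$ pointwise and moves $x$.

In $M^*\rtimes_\theta\mathbb Z\in\mathcal K$, the implementing unitary commutes with $\pi(\Gamma)$ but not with $x$. Thus $\nu(x)>0$ there. But $\nu(x)=0$ in $\mathbf M$, which is e.c. This contradiction shows that $N\subseteq Q$.

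By Lemma 2(1), the algebra $Q*_A(A\,\bar\otimes\,L(\mathbb Z))\in\mathcal K$ embeds in $\mathbf M$ over $Q$. Let $u$ be the image of the generator of $L(\mathbb Z)$. Freeness gives $E_Q(uxu^*)=E_A(x)$ for $x\in Q$, and (1) follows. ∎

Lemma 3 lets us quantify over $A_1$. If $h$ is $L$-Lipschitz, then
$$\inf_{x\in A_1}h(x)=\inf_x\big(h(x)+L\alpha(x;p)\big),\tag{2}$$
and dually for suprema.

**Lemma 4.** For each $k$ there is a $k$-tuple $F(z;\bar w,e)$ of $*$-polynomials, 8-Lipschitz in $z$, with the following property. Let $Q\in\mathcal K$ be separable, let $m\leq\infty$, and let $(\bar x_j)_{j\in\mathbb Z_m}$ be a family in $Q_1^k$. Then some separable extension $\widetilde Q\in\mathcal K$ contains contractions $\bar w,e$ and commuting independent $m$-uniform unitaries $s,t$ such that
$$F(\lambda s^j;\bar w,e)=\bar x_j\qquad(|\lambda|=1,\ j\in\mathbb Z_m).$$
If $m$ and $\dim Q$ are finite, so is $\dim\widetilde Q$.

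*Proof.* For finite $m$, put
$$\widetilde Q=\big((Q\otimes M_2(\mathbb C))^{\bar\otimes\,\mathbb Z_m}\rtimes\mathbb Z_m\big)\otimes L(\mathbb Z_m).$$
Let $s$ implement the shift from position $j$ to position $j+1$, and let $t$ generate the last factor. Identify $Q$ with its copy in position $0$, and let $e=1\otimes e_{12}$ in that position.

Given unitaries $y_j\in Q$, put $w=\bigotimes_j\operatorname{diag}(y_j,1)$. For $z=\lambda s^j$, the elementary tensor $z^*wz$ has $\operatorname{diag}(y_j,1)$ in position $0$. Therefore
$$c:=(z^*wz)\,e\,(z^*wz)^*=y_j\otimes e_{12},\qquad ce^*+e^*c=y_j .$$
The polynomial $ce^*+e^*c$ is 8-Lipschitz in $z$. Every contraction in $Q$ is the average of two unitaries in $Q$. So we use $2k$ unitaries $w$ and take each coordinate of $F$ to be the average of two such polynomials.

For $m=\infty$, apply the finite case with $m=2l+1$ to $(\bar x_j)_{|j|\leq l}$. Take an ultraproduct over $l$, and pass to the subalgebra generated by $Q,s,t,\bar w,e$. ∎

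**Proposition 5.** For each $k$ and rational $\varepsilon>0$ there is a $[0,1]$-valued formula $\rho(\bar x;p)$, 1-Lipschitz in $\bar x$, with the following property. Let $X\subseteq M_1^k$, where either

- (a) $M$ is a II₁ factor and $X$ is a finite set of tuples from one matrix subfactor, or
- (b) $M=R$ and $X$ is finite, or
- (c) $M=\mathbf M$ and $X$ is countable.

Then some $p$ *codes* $X$, meaning that
$$|\rho(\bar x;p)-\min(1,d(\bar x,X))|\leq\varepsilon\quad\text{for all }\bar x.$$

*Proof.* Case (b) follows from (a) with $\varepsilon/2$, by approximating $X$ inside a matrix subfactor. Consider (a) and (c), first with $X\neq\emptyset$.

List $X$, with repetitions, as $(\bar x_j)_{j\in\mathbb Z_m}$, where $m$ is admissible in (a) and $m=\infty$ in (c). Apply Lemma 4, taking for $Q$ the matrix subfactor in (a), and a separable elementary subalgebra containing $X$ in (c).

In both cases $\widetilde Q$ embeds in $M$ over $Q$. In (c) this is Lemma 2(1). In (a), we have $\widetilde Q=Q\otimes(Q'\cap\widetilde Q)$, and the second factor is finite-dimensional, so it embeds in the II₁ factor $Q'\cap M$.

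Let $A=W^*(s)$, $B=W^*(t)$ and $C=W^*(st)$. Lemma 3 applies to each of them. Put
$$\beta(z)=1-\sup_{y\in B_1,\,v\in C_1}\operatorname{Re}\tau(zyv^*).$$
For $z=\sum z_js^j\in A_1$, $y=\sum y_jt^j$ and $v=\sum v_j(st)^j$, we have $\tau(zyv^*)=\sum z_jy_j\overline{v_j}$. Cauchy–Schwarz, with equality for suitable monomials $y,v$, gives $\beta(z)=1-\max_j|z_j|$. Thus $\beta$ vanishes on $Z=\{\lambda s^j:|\lambda|=1,\ j\in\mathbb Z_m\}$, and $d(z,Z)^2\leq2\beta(z)$ on $A_1$.

Since $F(Z)=X$, every $z\in A_1$ satisfies
$$d(F(z),X)\leq8\sqrt{2\beta(z)}\leq\varepsilon+32\beta(z)/\varepsilon.$$
Consequently
$$h(\bar x)=\inf_{z\in A_1}\big(d(\bar x,F(z))+32\beta(z)/\varepsilon\big)$$
lies between $d(\bar x,X)-\varepsilon$ and $d(\bar x,X)$.

By (2), $h$ is given by a formula that depends only on $k$ and $\varepsilon$. It is 1-Lipschitz in $\bar x$ for all values of its parameters. Put $\rho=\max([h],\|o\|_2)$, with one more parameter $o$. Take $o=0$ if $X\neq\emptyset$, and $o=1$ otherwise. ∎

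## 4. Interpreting arithmetic

To remove the parameters, we must control what $\rho$ defines for arbitrary $p$.

### Two-valued statements

A $[0,1]$-valued formula $\delta(p)$ *parametrizes* a set $D$ if we are given a surjection $p\mapsto|p|$ from $\{\delta>0\}$ onto $D$ such that $\delta$ has supremum 1 on every fibre. A $[0,1]$-valued formula *decides* a statement about elements of parametrized sets if, on their parameters, it equals 1 when the statement is true and 0 when it is false.

Decided statements are closed under negation, conjunction and quantification. Use
$$1-\theta,\qquad\min(\theta,\theta'),\qquad\sup_p\min(\delta(p),\theta).$$
An algebra *interprets* a relational structure if its sorts are parametrized, and its relations and equality are decided, by formulas without further parameters. Each first-order formula $\theta$ then has a computable translation $\theta^*$ that decides it.

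An assertion "whenever $\theta_1,\dots,\theta_r>0$, we have $\chi\leq0$" says that $\sup\min(\theta_1,\dots,\theta_r,\chi)\leq0$. It therefore transfers to elementarily equivalent algebras. Being an interpretation is expressed by assertions of this form. So, in an elementarily equivalent algebra, the same formulas interpret an elementarily equivalent structure.

### Discrete sets

Let $\rho_k$ be the formula of Proposition 5 for $k$-tuples, with $\varepsilon=0.001$. Write $\rho(x)=\rho_1(x;p)$. Let $\Delta(p)$ be the maximum of
$$\sup_{x,y}\big(\min(d(x,y),1-d(x,y))-\rho(x)-\rho(y)\big)$$
and
$$\sup_x\min\Big(1-\rho(x),\ \inf_y\max\big(\rho(y),\,d(x,y)-\rho(x)\big)\Big).$$
Put
$$\gamma(p)=[2-200\Delta(p)],\qquad\delta_p(x)=[2-100\rho(x)],\qquad\mathrm{eq}(x,y)=[2-4d(x,y)].$$

Suppose $\gamma(p)>0$, that is, $\Delta(p)<0.01$. By the first term of $\Delta$, any two points of $\{\delta_p>0\}=\{\rho<0.02\}$ satisfy
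$$d(x,y)<0.05\quad\text{or}\quad d(x,y)>0.95.\tag{3}$$
The first alternative is therefore an equivalence relation. Let $D_p$ be its set of classes. By the second term of $\Delta$, each class contains a point with $\rho<0.01$, and hence with $\delta_p=1$. So $\delta_p$ parametrizes $D_p$, and $\mathrm{eq}$ decides equality.

If $p$ codes a 1-separated set $X$, the triangle inequality gives $\Delta(p)\leq0.002$. Then $\gamma(p)=1$, and $X$ is a set of representatives for $D_p$.

Let *small* mean finite when we work in $R$, and countable when we work in $\mathbf M$. Orthonormal families of unitaries show that every small cardinality occurs as $|D_p|$ with $\gamma(p)=1$.

**Lemma 6.** In $R$, the set $D_p$ is finite whenever $\gamma(p)>0$.

*Proof.* Choose $p'$ in a matrix subfactor $Q$ so that $\rho_1(\cdot\,;p')$ is uniformly within $0.001$ of $\rho$. Suppose $\rho(x)\leq0.01$. Conjugation by $v\in U(Q'\cap R)$ fixes $p'$, so $\rho(vxv^*)\leq0.012$. By (3) and connectedness of $U(Q'\cap R)$, we have $d(vxv^*,x)<0.05$ for all such $v$. Averaging gives $d(E_Q(x),x)\leq0.05$.

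Thus $E_Q$ maps suitable representatives of distinct classes to $0.85$-separated points of the compact set $Q_1$. ∎

### Relations

Suppose $\gamma(p_1),\dots,\gamma(p_k)>0$. Put
$$\mathrm{val}(q)=\Big[2-10\sup_{\bar x}\min\big(\delta_{p_1}(x_1),\dots,\delta_{p_k}(x_k),\ \rho_k(\bar x;q),\ 1-\rho_k(\bar x;q)\big)\Big].$$
If $\mathrm{val}(q)>0$, then $\rho_k<0.2$ or $\rho_k>0.8$ at each tuple where all $\delta_{p_i}(x_i)=1$. By (3) and the Lipschitz bound, on each product of classes either $\rho_k<1/4$ throughout or $\rho_k>3/4$ throughout. So $[2-4\rho_k]$ decides a relation $E_q\subseteq D_{p_1}\times\dots\times D_{p_k}$.

Every small relation $E$ equals $E_q$ for some $q$ with $\mathrm{val}(q)=1$. To see this, choose representatives of the classes, and let $q$ code the tuples that represent members of $E$. Then $\rho_k<0.051$ on products of classes in $E$, and $\rho_k>0.949$ on the others.

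It follows that $\sup_q\min(\mathrm{val}(q),\theta^*)$ decides "there is a relation satisfying $\theta$", provided that this statement has a small witness whenever it is true. All relation quantifiers below have this property.

**Proposition 7.** $R$ interprets $(\mathbb N,+,\cdot)$, and $\mathbf M$ interprets $(\mathbb N,\mathcal P(\mathbb N),+,\cdot,\in)$.

*Proof.* The set $D_p$ is infinite exactly when it carries a nonempty transitive irreflexive relation $E$ such that $E(a,b)$ implies $\exists c\,E(b,c)$. If there is such a relation, there is a countable one. In $R$ there is none, by Lemma 6. Hence, in both algebras, a formula $\mathrm{Fin}(p)$ decides whether $D_p$ is finite.

The formula $\delta_{\mathbb N}=\min(\gamma,\mathrm{Fin})$ parametrizes $\mathbb N$, with $|p|$ the cardinality of $D_p$. Equality, addition and multiplication are decided by asserting the existence of bijections
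$$D_p\to D_{p'},\qquad D_p\sqcup D_{p'}\to D_{p''},\qquad D_p\times D_{p'}\to D_{p''}.$$
The second bijection is given by two binary relations.

In $\mathbf M$, consider pairs $(p,q)$ with $\min(\gamma(p),\mathrm{val}(q))>0$, where $E_q$ is a binary relation on $D_p$. Assign to $(p,q)$ the set of finite out-degrees occurring in the directed graph $(D_p,E_q)$. Every subset of $\mathbb N$ arises from a countable graph, and hence from a pair with $\gamma=\mathrm{val}=1$. This parametrizes $\mathcal P(\mathbb N)$.

The number $|p'|$ belongs to this set exactly when $D_{p'}$ is in bijection with the out-neighbourhood of some vertex. So membership is decided. Equality of sets is decided by extensionality. ∎

In particular, the sentence $\sup_p\min(\gamma(p),1-\mathrm{Fin}(p))$ has value 0 in $R$ and value 1 in every infinitely generic factor.

## 5. Proofs of Theorems A and B

Write $R$ as the closure of $\bigcup_jM_{2^j}(\mathbb C)$. For each tuple length, fix a computable list $(\bar\mu_a)_{a\in\mathbb N}$ of the tuples of contractions in this union with entries in $\mathbb Q(i)$. Quantifiers may be restricted to these dense lists. Hence "$\varphi^R(\bar\mu_a)>r$" translates effectively into first-order arithmetic. Moreover:

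$(*)$ For fixed $n$, the relation $\varphi^R(\bar\mu_a)>r$, with $\varphi\in\Sigma_n$, is arithmetical in $(\varphi,a,r)$.

### Proof of Theorem A

(1) By Proposition 7, true second-order arithmetic reduces to $\mathrm{Th}(\mathbf M)$.

For the converse, let $Q$ be separable and e.c. Let $\varphi_Q(\bar a)$ be the value of $\varphi(\bar a)$ in an infinitely generic extension of $Q$. This is independent of the extension, by amalgamation over $Q$ and elementarity of embeddings between generics. For quantifier-free $\varphi$ it is the value in $Q$. By Löwenheim–Skolem,
$$(\sup_y\varphi)_Q(\bar a)=\sup\{\varphi_{Q'}(\bar a,b):Q\subseteq Q'\text{ separable and e.c.},\ b\in Q'_1\},$$
and dually for $\inf$. Separable algebras and their embeddings are coded by reals, using countable dense substructures. The recursion therefore translates each assertion $\varphi^{\mathbf M}>r$ effectively into second-order arithmetic.

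(2) The set of $\Sigma_1$ sentences that are $\leq0$ throughout $\mathcal K$ is arithmetical. For embeddable algebras this follows from $(*)$. For all algebras it follows from the completeness theorem [BP].

So the codes of separable members of $\mathcal K$ form an arithmetical set. By Lemma 1 with $n=0$, so do the codes of e.c. members. The theory of an algebra is a $\Delta^1_1$ function of its code. Thus the theories of separable e.c. members form a lightface $\Sigma^1_1$ set.

By (1), this set has a non-hyperarithmetical element. Harrison's effective perfect set theorem [Mo, 4F.1] says that such a $\Sigma^1_1$ set contains a nonempty perfect set. This proves (2), along the lines of the conditional result in [GH2].

(3) The theory of the finitely generic factors is given by finite forcing [FGHS, §6]. Its conditions may be taken to be the finite sets of strict rational quantifier-free inequalities satisfiable in $\mathcal K$. These form an arithmetical set, as in (2). Forcing values are defined by recursion on formulas, with suprema and infima only over conditions, constants and rationals. Hence this theory is computable from true first-order arithmetic. By (1), it differs from the infinitely generic theory. ∎

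### Proof of Theorem B

Proposition 7 and the translation preceding $(*)$ give the equivalence with first-order arithmetic. If $\mathrm{Th}(R)$ had axioms of bounded quantifier complexity, then by $(*)$ it would have an arithmetical set of axioms. By [BP] it would be arithmetical, contradicting Tarski's theorem.

Next suppose that every formula is a uniform limit on $R$ of $\Sigma_n$ formulas. For $a\in\mathbb N$, compute an existential formula $\mathrm{num}_a$ of arithmetic that defines $a$. Let $\theta$ define an arithmetical set $Y$, and choose $\psi\in\Sigma_n$ within $1/4$ of $\theta^*$. Then
$$a\in Y\iff\sup_p\min\big(\delta_{\mathbb N}(p),\mathrm{num}_a^*(p),\psi(p)\big)>1/2\ \text{ in }R.$$
These sentences have quantifier complexity bounded independently of $a$ and $Y$. By $(*)$, all arithmetical sets reduce to a single arithmetical set, which is impossible.

Finally, let $M$ be any II₁ factor, and let $\theta$ be a first-order sentence about one binary relation on a nonempty set. Consider
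$$\sup_{p,q}\min\big(\gamma(p),\mathrm{val}(q),(\theta\wedge\exists x\,x=x)^*\big),$$
where the translation refers to $(D_p,E_q)$. If $\theta$ has a finite model, this sentence has value 1 in $M$: represent the model on orthonormal unitaries in a matrix subfactor and use Proposition 5(a). If $\theta$ has no model, the value is 0. By Trakhtenbrot's theorem these two sets of sentences are recursively inseparable. So the values of sentences in $M$ are not computable, even to within $1/3$. ∎

## 6. Proof of Theorem C

We need one more external result, used only in this section.

**Ulam stability of matrix algebras** (Alekseev–Thom [AT1, Theorem B]). For every $\varepsilon>0$ there is $\eta>0$ such that the following holds for all $m$. Let $f:M_m(\mathbb C)_1\to R_1$ preserve, up to $\eta$ in $\|\cdot\|_2$, the unit, products, adjoints, multiplication by scalars of modulus at most 1, and sums that remain in the unit ball. Then $f$ is uniformly within $\varepsilon$ of a unital $*$-homomorphism into an amplification $R^t$ with $|t-1|<\varepsilon$.

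After decreasing $\eta$, we may take the homomorphism to be into $R$ itself. Indeed, make the trace of its unit equal to 1, by cutting with a projection in its relative commutant or by adding a small copy of $M_m(\mathbb C)$. Then conjugate by a unitary close to 1.

The next lemma lets the interpreted numbers name tuples of $R$, up to conjugacy.

**Lemma 8.** Fix a tuple length and $\varepsilon>0$. There are $\eta>0$ and a $[0,1]$-valued formula $\Lambda(\bar x,p)$ such that, in $R$, whenever $\delta_{\mathbb N}(p)>0$ and $|p|=a$:

1. If $d(\bar x,\bar\mu_a)\leq\eta$, then $\Lambda(\bar x,p)=1$.
2. If $\Lambda(\bar x,p)>0$, then $\bar x$ is within $\varepsilon$ of a unitary conjugate of $\bar\mu_a$.

*Proof.* Let $\eta<1/28$ be a small positive rational. From $a$, compute a matrix algebra $M_m(\mathbb C)\subseteq R$ containing $\bar\mu_a$, and an $\eta$-net $b_0,\dots,b_{l-1}$ of its unit ball with entries in $\mathbb Q(i)$. Consider the finitely many polynomials $T(\bar x;y_1,y_2,y_3)$ given by
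$$y_1+y_2-y_3,\quad y_1y_2-y_3,\quad y_1^*-y_2,\quad\lambda y_1-y_2,\quad y_1-1,\quad y_1-x_i,$$
where $\lambda\in\mathbb Q(i)$ ranges over a fixed finite $\eta$-net of the unit disc. Each is 1-Lipschitz in each variable. Let $S_a$ be the finite set, computable from $a$, of all $(T,j_1,j_2,j_3)$ with
$$\|T(\bar\mu_a;b_{j_1},b_{j_2},b_{j_3})\|_2\leq3\eta.$$

Suppose that contractions $c_0,\dots,c_{l-1}$ satisfy
$$\|T(\bar x;c_{j_1},c_{j_2},c_{j_3})\|_2\leq140\eta\quad\text{for all }(T,j_1,j_2,j_3)\in S_a.\tag{4}$$
Define $f(b)=c_j$, where $b_j$ is a net point nearest to $b$. Then $f$ satisfies the hypotheses of Ulam stability with error $141\eta$, and $d(f(\bar\mu_a),\bar x)\leq140\eta$. Unital embeddings of $M_m(\mathbb C)$ in $R$ are unitarily conjugate. So for $\eta$ small enough, independently of $a$, condition (4) implies the conclusion of (2).

It remains to express the existence of the $c_j$ by one formula. We index them by a linearly ordered set $(D_{p'},E_q)$. By Section 4, a formula $\mathrm{ord}(p,p',q)$ decides whether this is a linear order with exactly $l$ elements. The position of an element is its number of predecessors, which is decided by a bijection. Hence, for each $T$, a formula $\mathrm{test}_T(\bar z)$, with parameters $p,p',q$, decides whether the classes of $z_1,z_2,z_3$ have positions $j_1,j_2,j_3$ with $(T,j_1,j_2,j_3)\in S_a$.

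Let $\rho'(z,y)=\rho'(z,y;q')$ be the binary formula of Proposition 5 with error $\eta$. Write $\delta=\delta_{p'}$. Let $\mathrm{Err}$ be the maximum of
$$\sup_z\min\Big(\delta(z),\ \inf_{z',y}\max\big(1-\delta(z'),\,1-\mathrm{eq}(z,z'),\,\rho'(z',y)\big)\Big)$$
and, over all $T$, of
$$\sup_{\bar z,\bar y}\min\Big(\delta(z_1),\delta(z_2),\delta(z_3),\ \mathrm{test}_T(\bar z),\ \|T(\bar x;\bar y)\|_2-3\sum_{i=1}^3\rho'(z_i,y_i)\Big).$$
Put
$$\Lambda(\bar x,p)=\sup_{p',q,q'}\min\big(\gamma(p'),\ \mathrm{val}(q),\ \mathrm{ord}(p,p',q),\ [14-\mathrm{Err}/\eta]\big).$$

For (1), choose $p',q$ with the first three terms equal to 1. Choose $\zeta_j$ in the $j$-th class with $\delta(\zeta_j)=1$, and let $q'$ code $\{(\zeta_j,b_j):j<l\}$. The first part of $\mathrm{Err}$ is at most $\eta$. For $z$ in the $j$-th class and any contraction $y$, (3) and $d(y,b_j)\leq2$ give
$$d(y,b_j)\leq3\rho'(z,y)+3\eta.$$
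So the second part is at most $3\eta+\eta+9\eta=13\eta$. Thus $\Lambda=1$.

For (2), choose $p',q,q'$ making all four terms positive, so that $\mathrm{Err}<14\eta<1/2$. The first part of $\mathrm{Err}$ gives, for each $j$, a point $\zeta_j$ in the $j$-th class and a contraction $c_j$ with $\delta(\zeta_j)>1/2$ and $\rho'(\zeta_j,c_j)<14\eta$. The second part then bounds each norm in (4) by $14\eta+9\cdot14\eta=140\eta$. ∎

### Rigidity

Let $M$ be a separable $n$-closed model of $\mathrm{Th}(R)$. The formulas of Proposition 7 interpret in $M$ a structure $\mathfrak A\equiv(\mathbb N,+,\cdot)$.

**Step 1: an omitted type.** If every $\Pi_{n+1}$ formula were a uniform limit on $R$ of $\Sigma_{n+1}$ formulas, then by induction every formula would be. Theorem B excludes this. So fix $\varphi(\bar x)\in\Pi_{n+1}$ and a rational $\varepsilon>0$ such that $\varphi$ has uniform distance greater than $2\varepsilon$ from every $\Sigma_{n+1}$ formula. Let $L\geq1$ be an integer Lipschitz constant for $\varphi$.

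List all $\psi\in\Sigma_{n+1}$ with $\psi\leq\varphi$ on $R$. Replace each by
$$\sup_{\bar y}\big(\psi(\bar y)-Ld(\bar x,\bar y)\big),$$
which is $\Sigma_{n+1}$, is $L$-Lipschitz, and lies between $\psi$ and $\varphi$. Let $\psi_j$ be the maximum of the first $j+1$ resulting formulas. By Lemma 1, $\psi_j$ increases pointwise to $\varphi$ on $M$. So $M$ omits the type
$$\{\varphi(\bar x)-\psi_i(\bar x)\geq\varepsilon:i\in\mathbb N\}.\tag{5}$$

**Step 2: $\mathfrak A$ is standard.** Let $a(j)$ be the least $a$ with $\varphi(\bar\mu_a)-\psi_j(\bar\mu_a)>2\varepsilon$ in $R$. It exists by the choice of $\varphi$. By $(*)$, the function $j\mapsto a(j)$ is arithmetical, so its definition gives a total function on $\mathfrak A$.

Take $\Lambda$ from Lemma 8 with accuracy $\varepsilon/(2L)$. Formulas are invariant under unitary conjugation, so the following assertions hold in $R$.

- If $\delta_{\mathbb N}(p)>0$, then $\sup_{\bar x}\Lambda(\bar x,p)=1$.
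- For each fixed $i\in\mathbb N$: if $\delta_{\mathbb N}(p)>0$, $|p|=a(j)$ for some $j\geq i$, and $\Lambda(\bar x,p)>0$, then $\varphi(\bar x)-\psi_i(\bar x)\geq\varepsilon$.

Both transfer to $M$. Suppose $j\in\mathfrak A$ is nonstandard. Choose $p$ with $|p|=a(j)$ and $\bar x$ with $\Lambda(\bar x,p)>0$. Then $\bar x$ realizes (5), contradicting Step 1.

**Step 3: $M$ is hyperfinite.** Fix any tuple length and any $\varepsilon>0$, and take the corresponding $\Lambda$. By Lemma 8(1),
$$\inf_{\bar x}\sup_p\min\big(\delta_{\mathbb N}(p),\Lambda(\bar x,p)\big)=1$$
in $R$, and hence in $M$. Given $\bar x$ in $M$, choose $p$ making both terms positive. By Step 2, $a=|p|$ is a standard integer.

Let $M_m(\mathbb C)$ contain $\bar\mu_a$. The function $\inf_\iota d(\bar x,\iota(\bar\mu_a))$, where $\iota$ ranges over unital embeddings of $M_m(\mathbb C)$, is a definable predicate of II₁ factors, since matrix units lift from ultraproducts. So Lemma 8(2), for this fixed $a$, transfers to $M$, and $\bar x$ is within $2\varepsilon$ of a matrix subfactor. By the uniqueness theorem of Murray and von Neumann, $M\cong R$.

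An e.c. embeddable factor that is elementarily equivalent to $R$ is a $0$-closed model of $\mathrm{Th}(R)$. This gives the second assertion of Theorem C.

### Chains

Let $N_0\equiv R$ be separable and not isomorphic to $R$. Build separable models $N_0\preccurlyeq_nN_1\preccurlyeq_n\cdots$ of $\mathrm{Th}(R)$ as follows. By bookkeeping, treat every triple $(\psi,\bar a,\varepsilon)$, where $\psi\in\Sigma_{n+1}$, $\bar a$ comes from a fixed countable dense subset of the unit ball of some stage, and $\varepsilon>0$ is rational. When treating it at stage $i$, choose $N_{i+1}$ so that $\psi^{N_{i+1}}(\bar a)$ is within $\varepsilon$ of the supremum of $\psi(\bar a)$ over all models that $\preccurlyeq_n$-extend $N_i$.

Let $M$ be the completed union. Then $N_i\preccurlyeq_nM$ for all $i$, by the usual induction on quantifier blocks [S, §2]. If $M\preccurlyeq_nN\equiv R$, each treated triple satisfies
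$$\psi^N(\bar a)\leq\psi^{N_{i+1}}(\bar a)+\varepsilon\leq\psi^M(\bar a)+\varepsilon.$$
Hence $M\preccurlyeq_{n+1}N$.

If $M$ were a model of $\mathrm{Th}(R)$, it would therefore be $n$-closed, and so isomorphic to $R$. By Connes' theorem its subfactor $N_0$ would be hyperfinite, a contradiction. This completes the proof of Theorem C. ∎
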